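\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{Partially degenerate extrema and closed characteristics on starshaped hypersurfaces in $\R^6$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\noindent\bf Abstract} {\small We prove that an isolated fixed point of index one of a smooth symplectic map in dimension four, with multipliers $1,1,e^{\pm2\pi i\theta}$ and $\theta$ irrational, is accumulated by periodic orbits. No twist, finite order or Diophantine condition is needed. We deduce that a smooth starshaped hypersurface in $\R^6$ carries at least three closed characteristics, provided that those having a degenerate iterate have mean index greater than two.}

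\tableofcontents

\section{Introduction and main results}

We study symplectic fixed points that are a degenerate extremum in two directions and an irrational rotation in the other two. Let $f:(\R^4,0)\to(\R^4,0)$ be the germ of a $C^\infty$ symplectic diffeomorphism such that:
\begin{itemize}
\item[(H1)] the eigenvalues of $Df(0)$ are $1,1,e^{\pm2\pi i\theta}$, with $\theta\notin\Q$;
\item[(H2)] $0$ is an isolated fixed point, and its index $\deg(\id-f,0)$ equals $1$.
\end{itemize}

\begin{theorem}\label{local}
Under $(H1)$ and $(H2)$, every neighborhood of $0$ contains a periodic orbit of $f$ other than $\{0\}$.
\end{theorem}

Such fixed points appear when one counts closed characteristics without assuming convexity or non-degeneracy. Let $\Sigma\subset\R^6$ be a compact $C^\infty$ hypersurface, strictly starshaped with respect to the origin. We denote by $\Delta(x)$ the mean Conley--Zehnder index of a prime closed characteristic $x$. We call $x$ \emph{resonant} if its linearized return map, which acts on a four dimensional space, has a root of unity among its eigenvalues.

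\begin{theorem}\label{global}
If $\Delta(x)>2$ for every resonant prime closed characteristic $x$, then $\Sigma$ carries at least three geometrically distinct closed characteristics.
\end{theorem}

\begin{remark}
Irrational ellipsoids show that the bound is sharp. It is conjectured for every $\Sigma$, and we do not prove it in that generality. It was known for dynamically convex $\Sigma$ \cite{CGG}, in which case all the mean indices exceed $2$, and for non-degenerate $\Sigma$ under index conditions \cite{DLLQW,FZ}. For smooth hypersurfaces in $\R^6$, Theorem \ref{global} contains these results. The closest predecessors of Theorem \ref{local} are \cite{Hi,Gi,Yan}, where all the multipliers equal $1$; see Section \ref{remarks}.
\end{remark}

\section{Normal form}

We use coordinates $x=(w,z)\in\R^2\times\C$ and put $\rho=\pi|z|^2$. The flow of $X_K=J\nabla K$ is denoted by $\varphi^t_K$, and $R_t=\varphi_\rho^t$ multiplies $z$ by $e^{2\pi it}$. After a linear symplectic change, and possibly a change of sign of $\theta$, we have $Df(0)=U\oplus R_\theta$ with $U$ unipotent and as close to the identity as we wish.

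The usual formal normal form \cite{Ta} does not suffice, since $f-\id$ may vanish to infinite order along a curve. We expand in powers of the displacement instead.

\begin{definition}
Let $\I$ be the ideal of smooth germs generated by the components of $f-\id$. A germ is called flat if it belongs to $\I^N$ for every $N$.
\end{definition}

Derivatives of flat germs are flat. A flat change of $f$ affects neither $\I$ nor (H1), (H2). Borel's lemma holds in the following form: given $u_j\in\I^j$, there is $u$ with $u-\sum_{j<N}u_j\in\I^N$ for all $N$. Indeed, $0$ is an isolated zero of $f-\id$, so we can take $u=\sum\chi(|f-\id|/r_j)u_j$, where $\chi$ is a cut-off function and $r_j\to0$ fast enough.

\begin{lemma}\label{graph}
Let $F=(F_1,F_2)$ be a germ of $\R^2\times\R^d$ having $0$ as an isolated fixed point. Assume that $\partial_zF_1(0)=0$, that $\partial_wF_1(0)$ is unipotent, and that $1$ is not an eigenvalue of $\partial_zF_2(0)$. Then there is a germ $\zeta(w)$, with $\zeta(0)=0$, such that for $g(w)=F_1(w,\zeta(w))$ the error
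$$r(w)=F_2(w,\zeta(w))-\zeta(g(w))$$
belongs to every power of the ideal $\mathcal J$ generated by $u=g-\id$.
\end{lemma}

\begin{proof}
We start from the solution of $F_2(w,\zeta)=\zeta$, for which $r\in\mathcal J$. Suppose that $r=P(u)$, where $P$ is a homogeneous polynomial of degree $j\ge1$ with coefficients smooth in $w$. We add to $\zeta$ a term $Q(u)$ of the same type. Put $b=\partial_zF_1$ and $M=\partial_zF_2-D\zeta\, b$, evaluated on the graph of $\zeta$. Since $b(0)=0$, the ideal $\mathcal J$ does not change. Modulo $\mathcal J^{j+1}$, the new error is the value at $\xi=u$ of
$$P(\xi)+MQ(\xi)-Q\big(\xi+Du\,(\xi+\delta_{1j}\,bQ(\xi))\big).$$
At $w=0$ this expression is affine in $Q$. Its linear part $Q\mapsto MQ-Q\circ Dg(0)$ is invertible, because $Dg(0)$ is unipotent. By the implicit function theorem we can choose $Q$ so that the expression vanishes for all $\xi$. Induction and Borel's lemma conclude the proof.
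\end{proof}

A symplectic germ $h$ fixing $0$, with $Dh(0)$ close to the identity, has a generating function $G$, defined by
$$h(x)-x=X_G\Big(\frac{x+h(x)}2\Big),\qquad G(0)=0.$$
If $\partial_sh_s=X_{P_s}\circ h_s$ and $P_s(0)=0$, the Hamilton--Jacobi equation reads
\begin{equation}\label{HJ}
(\partial_sG_s)\Big(\frac{x+h_s(x)}2\Big)=P_s(h_s(x)).
\end{equation}
We write $\mathcal G(K)$ for the generating function of $\varphi^1_K$, and $(\nabla G)$ for the ideal generated by the first derivatives of $G$.

\begin{lemma}\label{interp}
Let $Dh(0)$ be unipotent and close to the identity, and let $G$ be $R_t$-invariant. There are invariant germs $K_2=G,K_3,\dots$ such that $K_{N+1}-K_N$ and $\mathcal G(K_N)-G$ belong to $(\nabla G)^N$.
\end{lemma}

\begin{proof}
Let $K$ have small Hessian, and put $v=\nabla K(x)$, $B=D^2K(x)$. Let $x_t$ be the orbit of $X_K$ with $x_0+x_1=2x$. Then $y_t=x_t-x$ belongs to $(\nabla K)$, and modulo $(\nabla K)^2$ it solves $\dot y=J(v+By)$, $y_0+y_1=0$. In particular
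\begin{equation}\label{vt}
\nabla K(x_t)\equiv 2e^{tBJ}(1+e^{BJ})^{-1}v \mod (\nabla K)^2 .
\end{equation}
Applying (\ref{HJ}) to $\varphi^1_{sK}$ and using Taylor's formula, we get
$$\mathcal G(K)\equiv K+r_B(v)\mod(\nabla K)^3.$$
Here $r_B$ is a quadratic form depending smoothly on $B$, and $r_0=0$ because $\langle v,Jv\rangle=0$.

Now take $B=D^2G(x)$ and $K_3=G+\langle Q\nabla G,\nabla G\rangle$, where $Q=Q(B)$ is the small symmetric matrix that solves
$$\langle Q\xi,\xi\rangle+r_{B+2BQB}\big((1+2BQ)\xi\big)=0\qquad\text{for all }\xi.$$
Then $\mathcal G(K_3)-G\in(\nabla G)^3$ and $(\nabla K_3)=(\nabla G)$. Moreover $K_3$ is invariant, and $JD^2K_3(0)=\log Dh(0)$ is nilpotent.

Let $N\ge3$ and $K=K_N$. We add to $K$ a term $Q(\nabla K)$, with $Q$ homogeneous of degree $N$ and smooth in $x$. By (\ref{HJ}) and (\ref{vt}), $\mathcal G(K)$ changes modulo $(\nabla G)^{N+1}$ by
$$\int_0^1Q\big(2e^{tBJ}(1+e^{BJ})^{-1}v\big)\,dt .$$
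At $x=0$ this is an average of commuting unipotent operators applied to $Q$. It is therefore invertible near $0$, and we can cancel the error. The equation is linear, so the correction can be averaged over $R_t$.
\end{proof}

\begin{proposition}\label{nf}
After a symplectic change of coordinates, and possibly replacing $f$ by $f^{-1}$, there is a smooth Hamiltonian
$$H=\theta\rho+K(w,\rho),\qquad K(0)=0,\quad dK(0)=0,$$
with the following properties. The function $K_0=K(\cdot,0)$ has a strict local minimum at $0$, which is an isolated and degenerate critical point. The map $f-\varphi^1_H$ and each of its derivatives are $O((K_0+\rho)^N)$ for every $N$.
\end{proposition}

\begin{proof}
We apply Lemma \ref{graph} to $f$. From $Dr(0)=0$ we get $D\zeta(0)=0$, so there are symplectic coordinates, tangent to the old ones, in which the graph is $\{z=0\}$. Now $\I$ is generated by $z$ and $g(w)-w$. Let $G$ be the generating function of $R_{-\theta}\circ f$. Its term of order one in $z$ is flat, and we discard it. Then
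$$f(w,z)=(g(w),M(w)z)+O(|z|^2),\qquad M(w)\in SL_2(\R).$$

Next we apply Lemma \ref{graph} to $(w,\xi)\mapsto(g(w),M(w)\cdot\xi)$, where $M(w)$ acts on the upper half plane near $\xi=i$. We obtain $S(w)\in SL_2(\R)$, with $S(0)=1$, such that $S(g(w))^{-1}M(w)S(w)$ is a rotation $e^{2\pi i\alpha(w)}$ up to a flat term. Conjugating $f$ by the flow of the Hamiltonian, quadratic in $z$, that corresponds to $\log S(w)$, we make the quadratic term of $G$ invariant up to a flat term.

For $j\ge3$, we conjugate $f$ by the time one map of $P=\sum_{a+b=j}\eta_{ab}(w)z^a\bar z^b$. By (\ref{HJ}), the value of $G$ at the midpoint associated with $x$ changes by $P(x)-P(f(x))+O(|z|^{j+1})$. To remove the coefficients with $a\ne b$ we thus have to solve equations of the form
$$\eta-e^{2\pi i(a-b)\alpha}\,\eta\circ g=c(w).$$
Since $(a-b)\theta\notin\Z$, Lemma \ref{graph} solves them up to flat terms: we apply it to $(w,\eta)\mapsto(g(w),e^{-2\pi i(a-b)\alpha}(\eta-c))$. By induction and Borel's lemma in $z$, we may assume that $G$ is invariant.

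Since $(\nabla G)\subset\I$, Lemma \ref{interp} and Borel's lemma give an invariant $K$ such that $f-R_\theta\circ\varphi^1_K$ is flat. Being invariant, $K$ is a smooth function of $(w,\rho)$. From $D\varphi_K^1(0)=U\oplus1$ we get $\partial_\rho K(0)=0$ and $\det D^2K_0(0)=0$.

We have $\varphi^1_{K_0}-\id=\big(\int_0^1D\varphi^t_{K_0}dt\big)X_{K_0}$, and the matrix is unipotent at $0$. Hence $\I=(z,\nabla K_0)$, and (H2) says that $0$ is an isolated zero of $\nabla K_0$ of degree $1$. In the plane, an isolated critical point that is not an extremum has degree at most $0$. So, passing to $f^{-1}$ and $-\theta$ if necessary, $K_0$ has a strict minimum. Finally $K_0\ge0$ gives $|\nabla K_0|^2\le CK_0$, and the estimate follows.
\end{proof}

\section{Periodic orbits near the fixed point}

Put $c_0=\mathrm{dist}(\theta,\frac12\Z)$. We fix a small closed disc $D$ centered at $0$, of area less than $1/2$, in which $K_0$ has no other critical point. We also take $D$ and $\rho_0>0$ so small that
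\begin{equation}\label{small}
|\partial_\rho K|\le c_0/200\qquad\text{on }D\times[0,\rho_0].
\end{equation}
We look for periodic orbits of $H$ whose non-degeneracy is polynomial in $K_0+\rho$. Such orbits survive the error in Proposition \ref{nf}.

\subsection{Estimates on the level curves}

A \emph{cycle} of a function $\Phi$ on $D$ is a regular closed component of a level set, contained in $\frac12D$. Its period under $X_\Phi$ is denoted by $\tau$.

\begin{lemma}\label{speed}
Let $\Phi$ range in a bounded subset of $C^\infty(D)$. There are constants $C,C_0$ such that the following holds for all large $T$.
\begin{itemize}
\item[(i)] If a cycle with $\tau\le T$ contains a point $w$ with $|\nabla\Phi(w)|\le T^{-7}$, then $\Phi$ has a critical point $p$ with $|p-w|\le CT^2|\nabla\Phi(w)|$ and $|\det D^2\Phi(p)|\ge T^{-2}/2$.
\item[(ii)] Let $\Gamma_h\subset\{\Phi=h\}$ be a smooth family of cycles, with $h$ in a closed interval $Y$ of length at least $1/T$. If $\tau\le T$, $|\tau'|\le T$, and each $\Gamma_h$ encloses an area at least $1/T$, then $|\nabla\Phi|\ge T^{-C_0}$ on all of them.
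\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $v(t)$ be the velocity of the orbit of $w$, and let $A=JD^2\Phi$ along this orbit. Then $\dot v=Av$ and $\ddot v=(\dot A-\det A)v$. Suppose that $|\det A|\le T^{-2}$ at $w$. As long as $t\le T$ and $|v|\le T^{-4}$, we have $|\ddot v|\le2T^{-2}|v|$, and hence $|v|\le CT^{-6}$. So these inequalities hold over a whole period. This contradicts Wirtinger's inequality, since $v$ has mean zero. Therefore $|\det D^2\Phi(w)|>T^{-2}$, and Newton's method gives $p$.

(ii) The critical points with $|\det D^2\Phi|\ge T^{-2}/2$ number at most $T^C$. They have disjoint Morse charts of size $T^{-C}$, whose derivatives up to order three, and those of their inverses, are bounded by $T^C$. By the area bound, the cycles stay at distance $T^{-C}$ from the extrema among these points. Let $\chi$ be a sum of cut-off functions in the charts of the saddles. By (i), $|\nabla\Phi|\ge T^{-C}$ on $\Gamma_h\cap\{\chi\neq1\}$, so
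$$\frac{d}{dh}\oint(1-\chi)\,dt=\oint\mathrm{div}\Big((1-\chi)\frac{\nabla\Phi}{|\nabla\Phi|^2}\Big)dt=O(T^C).$$
Near a saddle $p$ we have $\Phi=\Phi(p)+xy$, and $\chi$ times the area density is $g\,dx\,dy$ with $g(0)\ge T^{-C}$. A branch of $xy=\varepsilon=h-\Phi(p)$ contributes $\int_0^\infty g(x,\varepsilon/x)\,dx/x$ to $\oint\chi\,dt$. Differentiating and substituting $y=\varepsilon/x$, we see that its contribution to $\tau'$ is
$$\frac{-g(0)+O(T^C\sqrt{|\varepsilon|})}{\varepsilon}.$$
Consider the branches of $\Gamma_h$ with $|\varepsilon|\le T^{-C'}$, for a large $C'$. For them $\Phi(p)\notin Y$, since otherwise the family would run into $p$. Hence $\Phi(p)$ lies beyond the endpoint of $Y$ nearest to $h$, and all these contributions have the same sign. From $|\tau'|\le T$ we conclude that $|\varepsilon|\ge T^{-C''}$ for every branch. This gives the bound.
\end{proof}

For small $e>0$ the set $\{K_0=e\}$ is a cycle around $0$. Let $A(e)$ be the enclosed area, so that $\tau(e)=A'(e)$. On this cycle $|\nabla K_0|\le C\sqrt e$, and $K_0$ has no non-degenerate critical point. Thus Lemma \ref{speed}(i) gives
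\begin{equation}\label{tau}
\tau(e)\ge c\,e^{-1/14}.
\end{equation}

\begin{lemma}\label{levels}
There are arbitrarily small $E>0$ and closed intervals $Y\subset(0,E]$, of length at least $E^C$, on which
$$\tau\le1/E,\qquad|\nabla K_0|\ge E^7,\qquad|\tau'|\ge1,\qquad A(e)\ge1.02\,e\,\tau(e)+2E.$$
\end{lemma}

\begin{proof}
If $e\tau(e)>0.95A(e)$ for all small $e$, then $A(e)\le Ce^{0.95}$, against (\ref{tau}). So there are arbitrarily small $E$ with $A(E)\ge1.05E\tau_0$, where $\tau_0=\tau(E)$. Let $e_1<E$ be the largest level with $\tau(e_1)=1.01\tau_0$. On $[e_1,E]$ we have $\tau\le1.01\tau_0\le1/E$, so $|\nabla K_0|\ge E^7$ by Lemma \ref{speed}(i). We also have $A(e)\ge0.04\tau_0E+1.01\tau_0e$, which gives the last inequality since $\tau_0$ is large. At some point of this interval $|\tau'|\ge0.01\tau_0/E\ge2$. Since $\tau'$ and $\tau''$ are $O(E^{-C})$, we find $Y$ near that point.
\end{proof}

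\subsection{Persistence}

We fix a sequence $E\to0$ as in Lemma \ref{levels}, and a free ultrafilter on it. All objects now depend on $E$, and all statements are meant for $E$ in a set of the ultrafilter. A quantity is \emph{moderate} if it is $O(E^{-C})$ for some $C$, and \emph{negligible} if it is $O(E^C)$ for every $C$. A number that is not negligible has a moderate inverse.

\begin{definition}
A cycle $\Gamma\subset\{H(\cdot,\rho)=h\}$ with $\rho\ge0$, across which $H$ increases outwards, is tame if $\tau$ and $\sup_\Gamma|\nabla_wH|^{-1}$ are moderate, and $K_0+\rho\le E^c$ on $\Gamma$ for some fixed $c>0$.
\end{definition}

The area $F(h,\rho)$ enclosed by the cycles near a tame one is defined on a ball of non-negligible radius, and each of its derivatives is moderate. We have
$$F_h=\tau,\qquad -F_\rho=\psi:=\oint\partial_\rho H\,dt,$$
and $\varphi^\tau_H=R_\psi$ on the invariant set $M=\Gamma\times\{\pi|z|^2=\rho\}$.

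In the frame $(J\nabla_wH,\nabla_wH/|\nabla_wH|^2)$ the linearized planar flow is a shear of size $O(|t|\sup|\nabla_wH|^{-2})$. Let $k$ be moderate. By Duhamel's formula, each derivative of $\varphi_H^t$, $|t|\le k$, is then moderate on a neighborhood of $M$ of non-negligible size. There, by Proposition \ref{nf}, $f^j-\varphi^j_H$ is negligible in every $C^r$ norm for $0\le j\le k$.

The next lemma is a quantitative form of the argument of Birkhoff--Lewis \cite{BL} and Weinstein \cite{We}.

\begin{lemma}\label{persist}
Let $\Gamma$ be tame, and let $\varphi^k_H=\id$ on $M$ for a moderate integer $k\ge1$. Assume that, along $M$, the matrix $(D\varphi_H^k+1)^{-1}$ is moderate, the kernel of $D\varphi_H^k-1$ is $TM$, and its non-zero singular values are not negligible. Then $f$ has a periodic orbit at negligible distance from $M$.
\end{lemma}

\begin{proof}
Since $f$ is exact symplectic, the form $\omega(f^k(x)-x,\,df^k+dx)$ is the differential of a function $S$ near $M$. The critical points of $S$ at negligible distance from $M$ are fixed points of $f^k$. The derivatives of $S$ are moderate, and $\nabla S$ is negligible on $M$. At $m\in M$ the Hessian has $\dim M$ negligible eigenvalues, whose eigenspace is negligibly close to $T_mM$. The other eigenvalues are not negligible; let $\Pi(m)$ be their spectral projection.

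By the implicit function theorem there is $n(m)$ in the range of $\Pi(m)$, negligible in $C^1$, with $\Pi(m)\nabla S(m+n(m))=0$. At a maximum of $S(m+n(m))$ on the closed manifold $M$, the whole gradient vanishes.
\end{proof}

\subsection{Proof of Theorem \ref{local}}

The cycles $\{K_0=e\}$, $e\in Y$, are tame. On them put $\mu=\psi_h/\tau_h$. We distinguish three cases. In the first two we apply Lemma \ref{persist} to a set $M$ that tends to $0$ and lies at non-negligible distance from it, which proves the theorem. We then show that the third case does not occur.

\medskip\noindent\emph{Case 1: $\sup_Y\mathrm{dist}(\mu,\frac12\Z)$ is not negligible.}
Then $\mathrm{dist}(\mu,\frac12\Z)\ge\delta$ on a subinterval of length $\delta$, with $\delta$ not negligible. On it $\tau$ takes two consecutive values of $\frac1p\Z$, for some moderate integer $p$. By Cauchy's mean value theorem, the corresponding values of $p\psi$ differ by a value of $\mu$. So one of these two cycles has $\mathrm{dist}(p\psi,\frac12\Z)\ge\delta/2$. For $k=p\tau$ we have on $M=\Gamma\times\{0\}$
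$$D\varphi^k_H=(1-p\tau'\,X_{K_0}\otimes dK_0)\oplus R_{p\psi},$$
and Lemma \ref{persist} applies.

\medskip\noindent\emph{Case 2: $\det D^2F$ is not negligible at some tame cycle.}
Moving to a nearby cycle, we may assume that $\rho$ is not negligible. The map $(h,\rho)\mapsto(\tau,\psi)$ covers a ball of non-negligible radius, so we may also assume that $p\tau$ and $p\psi$ are integers, with $p$ a moderate integer. For $k=p\tau$ we have $\varphi_H^k=\id$ on the torus $M$, and there
$$D\varphi^k_H-1=p\,(X_\rho\otimes d\psi-X_H\otimes d\tau).$$
This matrix has square zero and two non-negligible singular values. Again Lemma \ref{persist} applies.

\medskip\noindent\emph{Case 3: neither of the above.}
Then $\mu-m$ is negligible on $Y$ for some $m\in\frac12\Z$. Put $a=\theta-m$, so that $|a|\ge c_0$. We continue the cycles $\{K_0=h\}$, $h\in Y$, as cycles of $a\rho+K(\cdot,\rho)$ at level $h$. Their area $\tilde F(h,\rho)=F(h+m\rho,\rho)$ satisfies
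$$\tilde F_h=\tau,\qquad-\tilde F_\rho=\sigma:=\psi-m\tau=\oint(a+\partial_\rho K)\,dt,\qquad\det D^2\tilde F=\det D^2F.$$
On $Y\times\{0\}$, $\sigma$ differs negligibly from a constant $\sigma_0$. We set
$$u(h,\rho)=\tilde F(h,\rho)-A(h)+\sigma_0\rho.$$

Choose a moderate $T$ larger than $1/E$, $1/|Y|$ and $1+\sup_Y(\tau+|\tau'|)$. Put $\eta=T^{-C_0}/2$. Let $\Lambda$ be a moderate bound for $\partial_h^4\tilde F$ on all cycles with $\tau\le T$ and $|\nabla_wH|\ge\eta$. Let $\gamma$ be a small constant times $\min(1/\Lambda,|Y|,E)$. Finally, let $\rho_1\le\rho_0$ be maximal such that the family exists on $Y\times[0,\rho_1]$ and satisfies
\begin{equation}\label{boot}
|\nabla_wH|\ge\eta,\qquad\|u(\cdot,\rho)\|_{C^2(Y)}\le\gamma .
\end{equation}
We show that the family extends beyond $\rho_1$.

First we locate the cycles, using (\ref{small}). If $a>0$, then $K_0+0.995a\rho\le h$ on them. Hence $\sigma_0\rho\le1.02hA'(h)$, and Lemma \ref{levels} gives $\tilde F\ge E$. If $a<0$, then
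$$\tfrac12\ge\tilde F\ge E+0.99|a|\rho A'(h),$$
so $|a|\rho\le CE^{1/14}$ by (\ref{tau}), while $K_0\le h+2|a|\rho$. In both cases $\tilde F\ge E$ and $K_0+\rho\le CE^{1/14}$. Thus the cycles are tame, they stay close to $0$, and $\rho_1<\rho_0$. Lemma \ref{speed}(ii) improves the first bound in (\ref{boot}) to $2\eta$.

Now let $h$ be at distance at least $3\gamma$ from $\partial Y$. By (\ref{boot}) and $|A''|\ge1$, the level curve of $\tau$ through $(h,\rho)$ is a graph over $[0,\rho]$ which stays within $2\gamma$ of $h$. Along it
$$\frac{d\sigma}{d\rho}=-\frac{\det D^2\tilde F}{\tilde F_{hh}},$$
which is negligible because we are not in Case 2. So $u_\rho=\sigma_0-\sigma$ and $u$ are negligible for these $h$. By interpolation, so are the first three $h$-derivatives of $u$. Taylor's formula near $\partial Y$ then bounds $\|u(\cdot,\rho)\|_{C^2(Y)}$ by $C\Lambda\gamma^2\le\gamma/2$.

Both bounds in (\ref{boot}) are therefore strict at $\rho_1$, which contradicts its maximality. \qed

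\section{Some remarks}\label{remarks}

Neither hypothesis of Theorem \ref{local} can be dropped. A sum of two irrational rotations satisfies (H2), and the time one map of $\theta\rho+w_1^3+w_1w_2^2$ satisfies (H1) and has index $0$. In both examples the origin is the only periodic point near $0$.

Hingston \cite{Hi} and Ginzburg \cite{Gi} showed that a totally degenerate extremum forces infinitely many periodic orbits, and \cite{GHHM} proves a version for Reeb flows. These arguments are global and do not place the orbits near the fixed point. On surfaces, accumulation by periodic points was proved by Yan \cite{Yan}. The theorem of Birkhoff and Lewis \cite{BL} is local and allows elliptic multipliers, but it assumes a twist condition. Here the twist comes from the degeneracy itself, through (\ref{tau}).

\section{Construction of the homology}

From now on $H$ is the $2$-homogeneous function on $\C^3$ with $\Sigma=\{H=1\}$. We assume that $\Sigma$ has finitely many prime closed characteristics $x_i$, with actions $a_i$ and mean indices $\Delta_i$. A number $t>0$ is \emph{regular} if it is not a multiple of any $a_i$.

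\subsection{Reduction and a vanishing lemma}

Let $K(s,z)$ be $2$-homogeneous in $z$, with Lipschitz gradient. For $z=\sum z_je^{2\pi ijs}\in H^{1/2}(S^1,\C^3)$ put
$$\mathcal A_K(z)=\pi\sum_jj|z_j|^2-\int_0^1K(s,z)\,ds.$$
Choose $N,M$ such that $K+\pi N|z|^2$ and $\pi M|z|^2-K$ are convex. The saddle point reduction of Amann and Zehnder \cite{AZ} is the $C^1$ function
$$\mathsf a_K(x)=\min_{y^+}\max_{y^-}\mathcal A_K(x+y^++y^-),$$
where $x$, $y^+$, $y^-$ have modes in $[-N,M]$, above $M$, and below $-N$ respectively. Let $B(K)$ be the part of the unit sphere where $\mathsf a_K<0$. For a field $\F$ we set
$$V_*(K)=\tilde H_{*+6N+2}(B(K);\F).$$
When $M$ increases, the cones $\{\mathsf a_K<0\}$ are related by a projection with convex fibers. When $N$ increases, the same holds for their complements, and Alexander duality applies. So $V(K)$, and the maps induced by $K\le K'$, do not depend on $N$ and $M$.

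We write $B_t=B(tH)$ and $V_t=V(tH)$, and denote by $W_t(q)$ the Poincar\'e polynomial of $V_t$. The circle acts on $B_t$ by rotation of the loops. For small $t$, $B_t$ is a homotopy sphere and $W_t=q^3$.

In Floer theory the next statement is due to Ginzburg and Shon \cite{GS}. We prove it in the present setting.

\begin{lemma}\label{depth}
There is $C_1$ such that $V_t\to V_{t'}$ is zero whenever $t,t'$ are regular and $t'\ge t+C_1$.
\end{lemma}

\begin{proof}
Choose $C_1$ with $2\pi|z|^2\le C_1H$. For $0<r<1$ let $P_r$ be the Poisson kernel, and put
$$b_r=\frac{e^{2\pi is}-r}{1-re^{2\pi is}},\qquad w_r=(b_r+r,0,0),\qquad K_r=tH+2\pi P_r(s)|z|^2.$$
The loop $w_r$ has only positive modes and encloses area $\pi$. It tends weakly to $0$ in $H^{1/2}$ as $r\to1$. An integer $N$ admissible for $tH$ is admissible for every $K_r$.

Let $x$ range in a compact subset of $B_t$ carrying its homology, and let $z=x+y^+(x)$, where $y^+(x)$ is the minimizer. These $z$ form a compact set in $H^1$. Let $\alpha,\beta\ge0$ with $\alpha+\beta=1$, and let $y$ have modes below $-N$. We have $\int P_r\,y\,\bar b_r=0$ and $\int P_r\,z\,\bar b_r\to0$. So the Cauchy--Schwarz inequality gives
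$$\int P_r|\alpha z+\beta w_r+y|^2\ge\beta^2+o(1).$$
Consequently
$$\mathcal A_{K_r}(\alpha z+\beta w_r+y)\le\mathcal A_{tH}(\alpha z+y)-\pi\beta^2+o(1)(1+\|y\|).$$
By uniform concavity, the maximum over $y$ is at most $\alpha^2\mathsf a_{tH}(x)-\pi\beta^2+o(1)$, which is negative for $r$ near $1$. Projecting $\alpha z+\beta w_r$ to the modes in $[-N,M]$, with $M$ large, we contract our compact set in $B(K_r)$. Hence $V_t\to V(K_r)$ is zero.

Finally, let $H_\lambda=\big(t+(t'-t)(\lambda P_r+1-\lambda)\big)H$ for $\lambda\in[0,1]$. These Hamiltonians dominate $tH$ and have no non-zero $1$-periodic orbit. So the sets $B(H_\lambda)$ are isotopic, and the maps $V_t\to V(H_\lambda)$ have constant rank. Since $H_1\ge K_r$ and $H_0=t'H$, the lemma follows.
\end{proof}

\subsection{Local homology}

Since $\mathsf a_{tH}$ decreases strictly in $t$, the sets $B_t$ are the sublevels of an invariant $C^1$ function. Its critical circles are the iterates $x_i^m$, at the levels $ma_i$, and it is smooth near them.

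Fix a prime orbit $x$ with return map $P$. Let $\theta_1,\theta_2\in\R/\Z$ be the arguments, divided by $2\pi$, of the two eigenvalues of the first kind of $DP$. Then $\Delta\equiv2\theta_1+2\theta_2$ modulo $2$. Put $((y))=y-\lfloor y\rfloor-\frac12$ for $y\notin\Z$ and $((y))=0$ for $y\in\Z$. We define the integer
$$\nu(m)=m\Delta-2((m\theta_1))-2((m\theta_2)),$$
which is an odd function of $m\in\Z$. Let $2\kappa(m)$ be the algebraic multiplicity of the eigenvalue $1$ of $DP^m$. Then
\begin{equation}\label{range}
|\nu(m)-m\Delta|+\kappa(m)\le2 .
\end{equation}

Let $L(x^m)$ be the critical groups at $x^m$ on a slice to the circle action, with the grading shifted by $6N+2$. We use the following standard consequences of Gromoll--Meyer theory \cite{GM} and of the index iteration formula \cite{Lo}; compare \cite{Vi,LLW}.
\begin{itemize}
\item[(L1)] $L(x^m)$ is supported in $[\nu(m)-\kappa(m),\nu(m)+\kappa(m)]$. If it is non-zero at an endpoint of this interval, it is one dimensional. Its dimension is bounded independently of $m$ and $\F$.
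\item[(L2)] The equivariant local homology of the circle $x^m$ over $\Q$ is the $\Z_m$-invariant part of $L(x^m)$. Its Poincar\'e polynomial is $q^{\nu(m)}Q_m(q)$, with $Q_m$ periodic in $m$. That of the ordinary local homology is $(1+q)q^{\nu(m)}Q_m(q)$. For large primes $p\nmid m$, one gets the same polynomials over $\F_p$.
\item[(L3)] If $x$ is not resonant, then $Q_m=1$ when $\nu(m)-\nu(1)$ is even, and $Q_m=0$ otherwise.
\item[(L4)] The Euler characteristic of $L(x^m)$ is the fixed point index of $P^m$.
\end{itemize}
For (L4), note that after a non-degenerate perturbation both numbers count the fixed points of $P^m$ with the sign $(-1)^{\mu_{CZ}}$.

We call \emph{generators} the elements of homogeneous bases of the rational equivariant groups in (L2). Each has a degree and an action.

We also need index recurrence, which goes back to Long and Zhu \cite{LZ}. Fix a common multiple $m_0$ of the periods in (L2) and of the denominators of the rational $\theta_l(x_i)$. A \emph{recurrence} is a large $t_*$, together with integers $k_i\in m_0\Z$, such that every $k_ia_i$ is close to $t_*$ and every $k_i\theta_l(x_i)$ is close to $0$ in $\R/\Z$. These are returns of a linear flow on a torus, so for any prescribed precision they occur with bounded gaps. Given $\ell$, if the precision is high enough, then $k_i\Delta_i$ is close to an even integer $d_i$ and
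\begin{equation}\label{rec}
\nu_i(k_i+m)=d_i+\nu_i(m)\quad(0<|m|\le\ell),\qquad\nu_i(k_i)=d_i+\epsilon_{i1}+\epsilon_{i2}.
\end{equation}
Here $\epsilon_{il}\in\{-1,0,1\}$ is the sign of the small number representing $k_i\theta_l(x_i)$. Since the closure of the linear flow is a group, there are also recurrences at which all these signs are reversed.

\section{Counting the generators}

We group the orbits into \emph{families} according to their slope $s=\Delta_i/a_i$, and ignore the families without generators. Within a family the numbers $d_i$ in (\ref{rec}) have a common value $d$. Let $n_j^{\cC}$ be the number of generators of degree $j$ in the family $\cC$, and let $n_j=\sum_{\cC}n_j^{\cC}$.

The combination of Lemma \ref{depth} with the Smith inequality is taken from \cite{Sh,CGG}. We use in addition the case of equality in that inequality.

\begin{proposition}\label{count}
Every family has positive slope, and:
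\begin{itemize}
\item[(i)] for $j\ge3$, $n^{\cC}_j$ equals a constant $D^{\cC}_0$ if $j$ is even and a constant $D_1^{\cC}$ if $j$ is odd;
\item[(ii)] the sums $D_0,D_1$ of these constants over the families satisfy $D_0=D_1+1$;
\item[(iii)] there are arbitrarily long intervals of large integers $j$ such that each generator of $\cC$ of degree $j+2$ has strictly larger action than some generator of $\cC$ of degree $j$;
\item[(iv)] $n_j\le n_{j-1}+n_{j+1}$ for $j\le2$.
\end{itemize}
\end{proposition}

\begin{proof}
By Lemma \ref{depth}, for large $t$ the polynomial $W_t$ is dominated by the local homology of the levels in $(t-C_1-1,t)$. So $\dim V_t$ is bounded, uniformly in $t$ and $\F$. Moreover, each degree of $V_t$ is within a fixed distance of $st$ for some slope $s$.

Take $\F=\F_p$ with $p$ a large prime. The fixed set of $\Z_p$ in $B_{pt}$, built with $pN,pM$, is $B_t$, built with $N,M$. The Smith inequality gives $\dim V_{pt}\ge\dim V_t$. Let $I_0$ be an interval on which $\dim V_t$ is maximal. Then $\dim V_t=\dim V_{t/p}$ for all regular $t\in p^kI_0$, $k\ge1$.

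Equality in the Smith inequality means that $H^*_{\Z_p}(B_t)\to H^*(B_t)$ is onto \cite[Chapter VII, Theorem 1.6]{Br}. The Borel construction for $\Z_p$ is a circle bundle over the one for $S^1$, with Euler class zero modulo $p$. Comparing Poincar\'e series, we see that the spectral sequence for $S^1$ collapses too. So for these $t$
$$H^*_{S^1}(B_t)\cong H^*(B_t)\otimes\F_p[u]$$
as an $\F_p[u]$-module.

Given $\ell$, take $p$ so large that every interval of some fixed length contains a subinterval of length $\ell+C_1+1$ free of multiples of the numbers $pa_i$. We then find arbitrarily distant intervals $(t_0,t_1)\subset p^kI_0$, of length $\ell$, such that $[t_0-C_1-1,t_1]$ contains no such multiple. Let $t\in(t_0,t_1)$ be a critical level, and let $c_t(q)$ count its generators. The class $u$ acts as zero on $H^*_{S^1}(B_{t+},B_{t-})$, so this module maps trivially to a free one. We get the exact sequence
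$$0\to H^*_{S^1}(B_{t+})\to H^*_{S^1}(B_{t-})\to H^{*+1}_{S^1}(B_{t+},B_{t-})\to0,$$
and hence
\begin{equation}\label{step}
W_{t+}-W_{t-}=(q-q^{-1})\,c_t,\qquad c_t\le q\,W_{t-}.
\end{equation}
For $t_0$ large, different slopes occupy disjoint ranges of degrees. So (\ref{step}) holds separately for the part $W_t^{\cC}$ of each family.

By (L2), a family has at least $c\ell$ generators in $(t_0,t_1)$. By (\ref{step}), the number of classes counted by $W^{\cC}_t$ is constant, and the sum of their degrees increases by $2$ for each generator. These degrees are $st+O(1)$, so taking $\ell$ large gives $s>0$.

Summing (\ref{step}) we get
$$\sum_{t_0<t<t_1}c^{\cC}_t=\frac{q\,(W^{\cC}_{t_0}-W^{\cC}_{t_1})}{1-q^2}.$$
Let $st_0+C<j<st_1-C$. Then $n^{\cC}_j$ is the number of classes of $W^{\cC}_{t_0}$ whose degree has the parity of $j-1$. Also, by (\ref{step}), a generator of degree $j+2$ needs a class of degree $j+1$ just below its level. That class was created by a generator of degree $j$, which proves (iii).

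At a recurrence, (\ref{range}) shows that the iterates $x_i^{k_i+m}$ with $m\le0$ have degrees at most $d+2$. So for any given $j\ge3$, (\ref{rec}) gives $n^{\cC}_{j}=n^{\cC}_{d+j}$ and $n^{\cC}_{j+2}=n^{\cC}_{d+j+2}$. For $\ell$ large we can place the recurrence well inside $(t_0,t_1)$, where the right hand sides are equal. This proves (i).

Critical circles do not change the Euler characteristic, so $W_{t_0}(-1)=-1$. This is (ii).

Finally, take $\F=\Q$ and $t$ large. Since the slopes are positive, $V_t$ vanishes in degrees at most $3$. The same then holds for the homology of $(B_t,B_\varepsilon)$ with $\varepsilon$ small, and hence for its equivariant homology. The Morse inequalities give (iv).
\end{proof}

\section{Application to closed characteristics}

A starshaped hypersurface in $\R^{2n}$ carries a closed characteristic by Rabinowitz \cite{Ra}, and it is expected to carry $n$ of them. For $n=2$ this is proved in \cite{CH,GHHM}. For $n=3$ the strictly convex case is due to Wang, Hu and Long \cite{WHL}, and the dynamically convex case, for every $n$, to \c Cineli, Ginzburg and G\"urel \cite{CGG}. Without convexity, Duan and Liu \cite{DL} obtain two closed characteristics when one of them has mean index greater than $2$.

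We need two facts on the degrees.

\begin{lemma}\label{parity}
The generators of an iterate $x^m$ occupy at most one even degree. Those of odd degree $j$ satisfy $|j-m\Delta|\le1$.
\end{lemma}

\begin{proof}
If neither $m\theta_l$ is an integer, then $\nu(m)$ is even and $\kappa(m)=0$. If exactly one is, then $\nu(m)$ is odd, $|\nu(m)-m\Delta|<1$ and $\kappa(m)\le1$. If both are, then $\nu(m)=m\Delta$ is even. In each case the claims follow from (L1).
\end{proof}

\begin{lemma}\label{linear}
Let $x$ be non-resonant, with generators of even degree and with $\Delta>0$ rational. If the number of its generators of degree $j$ is eventually periodic in $j$, then $\Delta$ is an even integer and $\nu(m)=m\Delta$ for all $m$.
\end{lemma}

\begin{proof}
This is clear if no multiplier has modulus one. If exactly two do, then $\Delta$ is irrational. In the remaining case $\theta=\theta_1$ is irrational, each iterate has one generator, and
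$$\nu(m)=2\big(\lfloor m\theta\rfloor+\lfloor m(\Delta/2-\theta)\rfloor+1\big).$$
We must show that the denominator $b$ of $\Delta/2$ is $1$.

For $m$ in the block $bi<m\le b(i+1)$, we have $bi\Delta\le\nu(m)\le b(i+1)\Delta$. So sorting the sequence $\nu(m)$ only permutes each block. By the hypothesis, the sum of $\nu(m)-m\Delta$ over the $i$-th block is then eventually periodic in $i$. Up to a constant this sum is $2S(bi\theta)$, where
$$S(y)=\sum_{l=1}^b\big(\lfloor y+l\theta\rfloor+\lfloor l(\Delta/2-\theta)-y\rfloor\big),\qquad y\in\R/\Z.$$
If $b>1$, the step function $S$ jumps at $y=-\theta$. But $bi\theta$ is dense along every arithmetic progression of $i$, so $S(bi\theta)$ cannot be eventually periodic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
Suppose that there are at most two prime orbits $x_1,x_2$. Let $r_i$ be the mean number of generators of even degree per iterate of $x_i$. It is rational, by (L2). Proposition \ref{count}(i) gives, for each family,
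\begin{equation}\label{density}
\sum_{x_i\in\cC}\frac{r_i}{\Delta_i}=\frac{D_0^{\cC}}2 .
\end{equation}

\medskip\noindent\emph{Step 1: $n_1=0$.}
Suppose that an iterate of $x_1$ has a generator of degree $1$. By Lemma \ref{parity}, $\Delta_1\le2$. So $x_1$ is not resonant, and all its generators have odd degree. Then $D_1\ge1$, and the $D_0\ge2$ generators in each even degree $j\geq4$ all come from $x_2$. By Lemma \ref{parity} this forces $\Delta_2\le2$, so $x_2$ is not resonant. By (\ref{density}) and Lemma \ref{linear} we get $\Delta_2=2$ and $D_0=1$, a contradiction.

\medskip\noindent\emph{Step 2: a generator of top degree.}
Now Proposition \ref{count} gives $n_2\le n_3=D_1<D_0$. Hence some family $\cC$ has $n_2^{\cC}<D_0^{\cC}$. Take any sufficiently precise recurrence, and count the $D_0^{\cC}$ generators of $\cC$ of degree $d+2$. The iterates $x_i^{k_i+m}$ with $m>0$ give $n_2^{\cC}$ of them, and those with $m<0$ give none, by (\ref{range}). So for some $x_i\in\cC$ the iterate $x_i^{k_i}$ has a generator of degree $d+2$. By (L1) and (\ref{rec}), there are three possibilities:
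\begin{itemize}
\item[(a)] $\kappa_i(k_i)=1$, and $x_i$ has one irrationally elliptic pair of multipliers;
\item[(b)] $\kappa_i(k_i)=2$;
\item[(c)] $x_i$ is non-resonant and elliptic, and $\epsilon_{i1}=\epsilon_{i2}=1$.
\end{itemize}

In case (a), $L(x_i^{k_i})$ is one dimensional and sits in an even degree. By (L4), the $k_i$-th iterate of the return map satisfies (H1) and (H2). Theorem \ref{local} then gives infinitely many closed characteristics, so (a) does not occur.

\medskip\noindent\emph{Step 3: case (b) does not occur.}
Say $i=1$. Then $x_1$ is resonant, and $\Delta_1>2$ is rational. By Lemma \ref{parity}, $x_1$ cannot fill all the large even degrees. So $x_2\in\cC$ and $r_2>0$. By (\ref{density}), $\Delta_2$ is rational, and so is $a_1/a_2$. The number of generators of $x_1$ of degree $j$ is eventually periodic, hence the same holds for $x_2$. By Lemma \ref{linear}, either $\Delta_2>2$, or every generator of $x_2^m$ has degree $m\Delta_2$.

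Let $t$ be any common multiple of $m_0a_1$ and $m_0a_2$, and put $j=st$. By periodicity, $x_1$ has a generator of degree $j+2$ and action $t$. By (\ref{range}) and the previous paragraph, every generator of smaller action has degree less than $j$. These $j$ form an arithmetic progression, which contradicts Proposition \ref{count}(iii).

\medskip\noindent\emph{Step 4: conclusion.}
So (c) holds, say for $x_1$. Take a recurrence with the opposite signs. There $\nu_1(k_1)=d-2$, so (c) must hold for $x_2$, which therefore belongs to $\cC$ and has $\nu_2(k_2)=d+2$. Both orbits are now non-resonant and elliptic. Hence every iterate has exactly one generator, and its degree is even. By Proposition \ref{count}(iv), $\nu_i(m)\ge4$ for all $m\ge1$. Since $\nu_i$ is odd, (\ref{range}) and (\ref{rec}) show that no iterate has degree $d$. This contradicts $n_d=D_0\ge1$.
\end{proof}

\end{document}
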